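\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\UPP}{\mathrm{UPP}}
\newcommand{\srank}{\mathrm{rank}_{\pm}}
\newcommand{\tdeg}{\deg_{\pm}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\E}{\mathbf{E}}

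\title{Sign-Rank Lower Bounds from Threshold Degree:\\
A Lifting Theorem for Unbounded-Error Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the sign-rank of a composed matrix depends on its outer function.
Let $f$ be a Boolean function on $n$ bits, possibly partial, with threshold degree $d\ge 1$.
Replace each input of $f$ by the inner product modulo $2$ of two $b$-bit strings, one held by each of two players.
We prove that the resulting matrix has sign-rank $2^{\Theta(bd)}$ whenever $b\ge 30\log_2(en/d)$.
This settles the problem of finding a generic query-to-communication lifting theorem for unbounded-error computation.
The standard route from threshold degree to sign-rank requires a smooth dual witness for $f$, whereas our theorem makes no assumption on $f$.
One consequence is that, for the class of juntas with any given link function, no feature map improves on the polynomial kernel by more than a polynomial.
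\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Background and Motivation}

A basic way to learn a class of Boolean functions is to map the examples into a feature space in which every function of the class becomes a halfspace.
The smallest dimension in which this can be done is the sign-rank of the matrix whose rows are the functions and whose columns are the examples.

\begin{definition}[Sign-Rank]
Let $F$ be a matrix whose entries are $+1$, $-1$, or undefined.
Its \emph{sign-rank} $\srank(F)$ is the least rank of a real matrix $P$ such that $F(x,y)P(x,y)>0$ whenever $F(x,y)$ is defined.
\end{definition}

The same quantity governs unbounded-error communication.
Here two players with private coins must output $F(x,y)$ with probability strictly above $1/2$, and $\UPP(F)$ denotes the number of bits they need to exchange.
Paturi and Simon~\cite{PS86} showed that $\UPP(F)=\log_2\srank(F)\pm O(1)$.
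This is one of the strongest two-party models for which explicit lower bounds are known.

The most common features are the monomials of low degree. They underlie, for instance, the algorithm of~\cite{KS04} for learning DNF formulas.
The degree that they require is the query analogue of $\UPP$.

\begin{definition}[Threshold Degree]
Let $\cD\subseteq\{0,1\}^n$ and $f:\cD\to\{\pm1\}$.
The \emph{threshold degree} $\tdeg(f)$ is the least degree of a real polynomial $p$ such that $f(z)p(z)>0$ for all $z\in\cD$.
\end{definition}

A lower bound on threshold degree rules out one feature map, while a lower bound on sign-rank must rule out all of them.
Gaps of this kind are bridged by \emph{lifting theorems}.
One fixes a small two-party function $g$ with values in $\{0,1\}$, called the gadget, and considers
\[
(f\circ g^n)(x,y)=f\bigl(g(x_1,y_1),\dots,g(x_n,y_n)\bigr),
\]
which is undefined when the argument of $f$ is outside $\cD$.
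A lifting theorem says that, for every $f$, the best protocol for $f\circ g^n$ is essentially to simulate a query algorithm for $f$.
Such theorems hold for deterministic~\cite{RM99,GPW18}, nondeterministic~\cite{GLMWZ16}, and bounded-error~\cite{GPW20,CFKMP21} communication.

For unbounded error, the available tool has been conditional.
A lower bound on $\tdeg(f)$ is certified by a solution of a dual linear program.
Sherstov~\cite{She11b} and Razborov and Sherstov~\cite{RS10} showed how to lift this certificate when it is \emph{smooth}, meaning that it puts substantial mass on almost every point of the cube.
Smoothness has to be established separately for each function, and it cannot hold when the domain $\cD$ is sparse.
Bun, Mande, and Thaler~\cite[Section~1.2]{BMT21} point out the absence of a generic theorem, which leaves the following question.

\begin{center}
\emph{Is there a small gadget $g$ such that $f\circ g^n$ has large sign-rank\\
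for every function $f$ of large threshold degree?}
\end{center}

\subsection{Our Results}

We answer the question affirmatively.
Let $\IP_b(x,y)=\sum_{i=1}^b x_iy_i \bmod 2$ be the inner product gadget.
Logarithms are in base $2$.

\begin{theorem}[Lifting Theorem]\label{thm:main}
Let $f$ be a total or partial Boolean function on $n$ bits with $d=\tdeg(f)\ge1$.
For every integer $b\ge 30\log(en/d)$,
\[
2^{bd/21}\;\le\;\srank(f\circ \IP_b^n)\;\le\;2^{2bd}.
\]
In particular, $bd/21-O(1)\le\UPP(f\circ\IP_b^n)\le 2bd+O(1)$.
\end{theorem}

Thus a single gadget on $O(\log n)$ bits works for all functions on $n$ bits, and a gadget of constant size works when $d=\Omega(n)$.
The lower bound passes to any gadget that contains $\IP_b$ as a submatrix, such as the index gadget with tables of length $2^b$.
Theorem~\ref{thm:formal} gives a more precise bound, and Table~\ref{tab:results} compares it with earlier methods.

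\begin{table}[t]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
Method & Requirement on $f$ & Gadget length & Measure bounded\\
\midrule
Pattern matrices~\cite{She11a} & none & $O(1)$ & discrepancy\\
Smooth witnesses~\cite{She11b,RS10} & smooth dual witness & $O(1)$ & sign-rank\\
Theorem~\ref{thm:main} & none & $O(\log(en/d))$ & sign-rank\\
\bottomrule
\end{tabular}
\caption{Ways of lifting threshold degree $d$ on $n$ bits. Small discrepancy does not imply large sign-rank, so the first row gives no bound on $\UPP$.}
\label{tab:results}
\end{table}

The theorem has a direct interpretation in learning.
For a total function $f$ on $n$ bits and $m\ge n$, let $\cC_{f,m}$ be the class of functions on $\{0,1\}^m$ obtained by applying $f$ to $n$ distinct coordinates.

\begin{corollary}[Optimality of the Polynomial Kernel]\label{cor:kernel}
Let $f:\{0,1\}^n\to\{\pm1\}$ have threshold degree $d\ge1$, and let $m\ge(4n)^{18}$.
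Then $m^{d/14}\le\srank(\cC_{f,m})\le(m+1)^d$.
\end{corollary}

The upper bound is attained by the monomials of degree at most $d$.
We prove the corollary in Section~\ref{sec:apps}, where we also derive a lifting theorem for approximation by rational functions.

\begin{remark}
When $d=o(n)$, our gadget grows with $n$.
We do not know whether a gadget of constant size suffices for every $f$.
For functions that do have a smooth witness, the method of~\cite{RS10} can therefore give a smaller matrix than ours.
\end{remark}

\subsection{Overview of Techniques}\label{ssec:techniques}

Our proof has parallels with the moment-matching argument that Diakonikolas, Kane, Pensia, Pittas, and Stewart~\cite{DKPPS21} developed for list-decodable regression.
They obtain their hard distribution from linear programming duality, without a formula for it.
They control the mass at a single point $a$ through the extremal ratio $\sup_p p(a)^2/\E[p^2]$ over polynomials of low degree.
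They also choose the reference distribution to suit this ratio, and carry out the analysis after conditioning on the label.
Similar steps appear below, with the column space of an unknown low-rank matrix in place of the polynomials.

\paragraph{Duality and reweighting}
Duality gives two distributions, supported on $f^{-1}(1)$ and $f^{-1}(-1)$, whose moments agree below degree $d$.
Let $\psi$ be their difference.
Beyond moment matching, we use only that $\psi$ can be supported on at most $K=(en/d)^d$ points.
Such a witness is in general far from smooth.

Suppose that $P$ has rank $R$ and agrees in sign with $f\circ g^n$.
Write $z(x,y)$ for the string of gadget outputs.
Then $Q(x,y)=P(x,y)\psi(z(x,y))$ is a nonnegative matrix.
Forster's method~\cite{For02} would now normalize $P$ so that its entries are not too small on average.
This does not help, because $Q$ may be supported on an exponentially small fraction of the entries, and $P$ may be negligible on all of them.
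We instead rescale the rows and columns so that $\pi=Q^2$, squared entrywise, is a probability distribution with uniform marginals.
For $(X,Y)\sim\pi$, we then bound the entropy $H(X\mid Y)$ from both sides.

\paragraph{Moment matching forces low entropy}
Multiplying $\psi$ by the parity of all $n$ bits gives a polynomial of degree at most $n-d$.
Hence the columns of $Q$, multiplied by the parity of $z(x,y)$, lie in a fixed subspace of small relative dimension.
The parity patterns of different columns are spread evenly over many directions, so a typical one has a small projection on this subspace.
Yet each signed column agrees in sign with its pattern.
This is possible only if the column is concentrated on few entries, that is, if $H(X\mid Y)$ is small.

\paragraph{Low rank forces high entropy}
The extremal ratio shows that if a joint distribution is the entrywise square of a rank-$R$ matrix, then its mutual information is at most $\log R$.
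The matrix $Q$ has large rank, so this does not apply to $\pi$.
It does apply after conditioning on any rectangle on which $z(x,y)$ is constant.

To exploit this, we choose a gadget inside the inner product that has three families of such rectangles.
In each block, one player holds a point of a plane over a field of characteristic two, and the other holds a quadratic function on the plane.
Revealing a line through the point, the restriction of the function to that line, and the output bit leaves a rectangle.
We use lines in three directions.
Two of the three lines already determine the point, but all three restrictions are needed to determine the function.
Because of this imbalance, the three conditional bounds add up to an unconditional lower bound on $H(X\mid Y)$.
The loss is only $O(\log(KR))$ bits, with no term proportional to $n$, which is why a gadget of logarithmic length suffices.

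\subsection{Preliminaries}

\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$ and identify $\{0,1\}$ with $\F_2$.
For $S\subseteq[n]$, let $\chi_S(z)=(-1)^{\sum_{i\in S}z_i}$, and abbreviate $\chi=\chi_{[n]}$.
The functions $\chi_S$ are orthogonal, and those with $|S|\le j$ span the polynomials of degree at most $j$ on the cube.
Inner products and norms of real vectors use the counting measure.
A \emph{rectangle} is the product of a set of rows and a set of columns.
The Shannon entropy and mutual information, in bits, are denoted by $H$ and $I$.

\paragraph{Finite Fields}
Let $\F$ be the field with $q=2^k$ elements, and let $\Tr:\F\to\F_2$ be the trace.
The trace is $\F_2$-linear and satisfies $\Tr(t^2)=\Tr(t)$.
The bilinear form $\Tr(st)$ is nondegenerate.
Every $\gamma\in\F$ has a unique square root $\sqrt\gamma$.

\paragraph{Two Standard Facts}
Both facts below are proved in Appendix~\ref{sec:app}.
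The first is a case of matrix scaling~\cite{SK67,Csi75}.

\begin{fact}\label{fact:scaling}
Let $M$ be a nonzero nonnegative matrix, and suppose that the uniform distribution on its support has uniform marginals.
Then there are positive weights $a(x)$ and $a'(y)$ such that $a(x)a'(y)M(x,y)$ is a probability distribution with uniform marginals.
\end{fact}

\begin{fact}\label{fact:binom}
Let $1\le d\le n$ and $K=(en/d)^d$.
Then $\sum_{j\le d}\binom nj\le K$.
Moreover, $\sum_{j\ge d}\binom nj\lambda^j\le K\lambda^d$ for all $0<\lambda\le d/n$.
\end{fact}

\subsection{Prior and Related Work}

Forster~\cite{For02} proved the first strong sign-rank lower bounds for explicit matrices, by combining a normalization of the representation with a spectral estimate.
The smooth-witness method~\cite{She11b,RS10} joins his argument with Sherstov's pattern matrices~\cite{She11a}.
It has been applied to constant-depth circuits~\cite{RS10,BT16,SW19}, to statistical zero knowledge~\cite{BCHTV17}, and to the intersection of two majorities~\cite{BMT21}.
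More recently, Frick, Hosseini, and Vasileuski~\cite{FHV26} developed a topological method for sign-rank, and Bun and Juvekar~\cite{BJ26} proved that the communication class $\UPP$ is not closed under intersection.
We are not aware of an earlier lifting theorem for sign-rank that covers all outer functions.

Several ingredients of our proof have precedents.
The dual description of threshold degree is classical and predates~\cite{DKPPS21}; see~\cite{ABFR94,OS10}.
So is the observation that multiplication by parity turns a dual witness into a polynomial of degree at most $n-d$.
Rank bounds for lifts of such polynomials drive the lifting theorems for span programs and Nullstellensatz degree~\cite{RPRC16,PR18,dRMNPRV20}, and Lemma~\ref{lem:upper} adapts that idea to sign constraints.
The offset bits of our gadget are taken from pattern matrices.
Lemma~\ref{lem:info} is a special case of Holevo's bound~\cite{Hol73}.
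What is new here is the entropy bound of Theorem~\ref{thm:entropy}, and its combination with these tools to remove the need for smoothness.

\section{Upper Bound on Sign-Rank}

We first record the standard simulation, which gives the easy half of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:easy}
Let $p$ be a polynomial of degree at most $d$ on $\{0,1\}^n$, where $1\le d\le n$.
Then the matrix $p\circ\IP_b^n$ has rank at most $(en/d)^d\,2^{bd}$.
\end{lemma}

\begin{proof}
The matrix $\chi_S\circ\IP_b^n$ is a tensor product of $|S|$ matrices of order $2^b$ and $n-|S|$ all-ones matrices.
Its rank is therefore at most $2^{b|S|}$.
Sum over $|S|\le d$ and apply Fact~\ref{fact:binom}.
\end{proof}

\section{Main Result: Proof of Theorem~\ref{thm:main}}\label{sec:main}

We prove the lower bound for the following gadget, which is a submatrix of the inner product.

\begin{definition}[Quadratic Gadget]\label{def:gadget}
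Let $\F$ be the field with $q=2^k$ elements, where $k\ge1$.
The first player holds a point $w=(u,v)\in\F^2$ and a bit $c\in\F_2$.
The second player holds $y=(\alpha,\beta,\gamma,\delta)\in\F^3\times\F_2$, which we also regard as the function
\[
y(u,v)=\delta+\Tr(\alpha u+\beta v+\gamma uv).
\]
The gadget is $g_q((w,c),y)=c+y(w)\in\F_2$.
\end{definition}

\begin{theorem}[Sign-Rank Lower Bound]\label{thm:formal}
Let $f:\cD\to\{\pm1\}$, where $\cD\subseteq\{0,1\}^n$, have threshold degree $d\ge1$.
For every $q=2^k$ with $k\ge1$,
\[
\srank(f\circ g_q^n)\;\ge\;\left(\frac{q^2}{(en/d)^8}\right)^{d/7}.
\]
\end{theorem}

\noindent\textbf{Notation}:
The rows of $f\circ g_q^n$ are indexed by $x=(w,c)\in\cX=(\F^2)^n\times\F_2^n$, and its columns by $y\in\cY=(\F^3\times\F_2)^n$.
We write $y(w)=(y_1(w_1),\dots,y_n(w_n))$, so the string of gadget outputs is
\[
z(x,y)=c+y(w)\in\F_2^n.
\]
We set $K=(en/d)^d$ and $R=\srank(f\circ g_q^n)$.

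\medskip
The proof works with a function $\psi:\F_2^n\to\R$ and a matrix $P\in\R^{\cX\times\cY}$ that have three properties.
\begin{enumerate}[label=(\Roman*),leftmargin=*]
\item\label{P1} The support $\cZ$ of $\psi$ has at most $K$ points, and $\langle\psi,\chi_S\rangle=0$ whenever $|S|<d$.
\item\label{P2} The matrix $P$ has rank $R$, and $Q(x,y):=P(x,y)\,\psi(z(x,y))$ is nonnegative for all $x,y$.
\item\label{P3} The function $\pi(x,y):=Q(x,y)^2$ is a probability distribution on $\cX\times\cY$ with uniform marginals.
\end{enumerate}

We obtain $\psi$ by duality and $P$ by reweighting.

\begin{lemma}\label{lem:exist}
There exist $\psi$ and $P$ with Properties~\ref{P1}, \ref{P2}, and~\ref{P3}.
\end{lemma}

\begin{proof}
Consider the vectors $\bigl(f(z)\chi_S(z)\bigr)_{|S|<d}$ for $z\in\cD$.
They lie in a space of dimension $D=\sum_{j<d}\binom nj$.
If the origin were outside their convex hull, a separating hyperplane would give a polynomial $p$ of degree less than $d$ with $fp>0$ on $\cD$.
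This contradicts $\tdeg(f)=d$.
By Carath\'eodory's theorem, the origin is therefore a convex combination of at most $D+1$ of these vectors, and $D+1\le K$ by Fact~\ref{fact:binom}.
Let $\cZ\subseteq\cD$ be the set of points with positive weight $\mu(z)$ in this combination.
Put $\psi=\mu f$ on $\cZ$ and $\psi=0$ elsewhere.
This gives Property~\ref{P1}.

Let $P_0$ be a matrix of rank $R$ that agrees in sign with $f\circ g_q^n$ on its defined entries.
Then $Q_0(x,y)=P_0(x,y)\psi(z(x,y))$ is positive when $z(x,y)\in\cZ$ and is zero otherwise.
For fixed $y$ and uniform $x$, the string $z(x,y)$ is uniform because of the bits $c_i$.
For fixed $x$ and uniform $y$, it is uniform because of the bits $\delta_i$.
So the support of $Q_0$ occupies the same fraction $|\cZ|/2^n$ of every row and every column.
Fact~\ref{fact:scaling} thus applies to $M(x,y)=Q_0(x,y)^2$ and yields weights $a,a'$.
The matrix $P(x,y)=\sqrt{a(x)a'(y)}\,P_0(x,y)$ has Properties~\ref{P2} and~\ref{P3}.
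\end{proof}

Fix such $\psi$ and $P$, and let $(X,Y)\sim\pi$.
The next lemma is the only place where the vanishing moments of $\psi$ and the signs of $P$ are used.

\begin{lemma}\label{lem:upper}
If $q^2\ge n/d$, then $H(X\mid Y)\le 2(n-d)k+\log(K^2R)$.
\end{lemma}

\begin{proof}
For each $y\in\cY$, define vectors $s_y,t_y\in\R^{\cX}$ by
\[
s_y(x)=\chi(z(x,y)),\qquad t_y(x)=Q(x,y)\,s_y(x)=P(x,y)\,(\psi\chi)(z(x,y)).
\]

We first show that all the $t_y$ lie in one small subspace.
By Property~\ref{P1}, the function $\psi$ is a combination of the $\chi_S$ with $|S|\ge d$.
Hence $\psi\chi$ is a combination of the $\chi_S$ with $|S|\le n-d$.
Let $U\subseteq\R^{\cX}$ be spanned by the functions $(w,c)\mapsto\chi_S(c)\,\phi\bigl((w_i)_{i\in S}\bigr)$, where $|S|\le n-d$ and $\phi$ is arbitrary.
Since $\chi_S(z(x,y))=\chi_S(c)\chi_S(y(w))$, the function $x\mapsto(\psi\chi)(z(x,y))$ belongs to $U$ for every $y$.
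By Fact~\ref{fact:binom} with $\lambda=q^{-2}$,
\[
\dim U\le\sum_{j\ge d}\binom nj q^{2(n-j)}\le Kq^{2(n-d)}.
\]
Let $V$ be the span of the pointwise products of a column of $P$ with an element of $U$.
Then
\begin{equation}\label{eq:dim}
t_y\in V\ \text{ for all }y,\qquad \dim V\le RKq^{2(n-d)}.
\end{equation}

Let $\Pi$ be the orthogonal projection onto $V$, and define
\[
m_y=\sum_{x:\;z(x,y)\in\cZ}(\Pi s_y)(x)^2.
\]
Because $Q\ge0$ and $t_y\in V$, we have $\|t_y\|_1=\langle t_y,s_y\rangle=\langle t_y,\Pi s_y\rangle$.
The vector $t_y$ vanishes unless $z(x,y)\in\cZ$, so the Cauchy--Schwarz inequality gives $\|t_y\|_1^2\le m_y\|t_y\|_2^2$.
Also, $t_y\neq0$ by Property~\ref{P3}, and $\pi(x\mid y)=t_y(x)^2/\|t_y\|_2^2$.
Jensen's inequality now yields
\[
m_y\;\ge\;\Bigl(\sum_x\sqrt{\pi(x\mid y)}\Bigr)^2
=\Bigl(\E_{x\sim\pi(\cdot\mid y)}\bigl[\pi(x\mid y)^{-1/2}\bigr]\Bigr)^2
\;\ge\;2^{H(X\mid Y=y)}.
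\]
Since $Y$ is uniform, averaging over a uniform $y$ and applying Jensen's inequality again gives
\begin{equation}\label{eq:jensen}
2^{H(X\mid Y)}\le\E_y[m_y].
\end{equation}

It remains to bound $\E_y[m_y]$.
Changing the bits $\delta_1,\dots,\delta_n$ of $y$ multiplies the whole vector $s_y$ by a sign, so $(\Pi s_y)(x)^2$ does not depend on these bits.
On the other hand, when $x$ and the rest of $y$ are fixed, these bits make $z(x,y)$ uniform.
Therefore
\begin{equation}\label{eq:shift}
\E_y[m_y]=\frac{|\cZ|}{2^n}\,\E_y\|\Pi s_y\|_2^2=\frac{|\cZ|}{2^n}\,\mathrm{trace}(\Pi G),
\qquad\text{where } G=\E_y\bigl[s_ys_y^{T}\bigr].
\end{equation}
The entries of $G$ are
\[
G\bigl((w,c),(w',c')\bigr)=\chi(c)\chi(c')\prod_{i=1}^n\E_{y_i}\Bigl[(-1)^{y_i(w_i)+y_i(w_i')}\Bigr].
\]
The $i$-th factor is $1$ if $w_i=w_i'$.
Otherwise it is $0$, because $\Tr\bigl(\alpha(u+u')+\beta(v+v')\bigr)$ is a uniform bit when $(u,v)\ne(u',v')$ and $\alpha,\beta$ are uniform.
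Thus $G$ is block diagonal, and each block is the rank-one matrix $\chi\chi^T$ of order $2^n$.
Its operator norm is $2^n$, so $\mathrm{trace}(\Pi G)\le2^n\dim V$.
Together with~\eqref{eq:dim}, \eqref{eq:jensen}, and~\eqref{eq:shift}, this gives
\[
2^{H(X\mid Y)}\le|\cZ|\dim V\le K^2R\,q^{2(n-d)}.\qedhere
\]
\end{proof}

The opposite bound is our main structural result.
It depends only on the rank of $P$, the size of $\cZ$, and the uniformity of the marginals.
We prove it in Section~\ref{sec:entropy}.

\begin{theorem}\label{thm:entropy}
Let $P\in\R^{\cX\times\cY}$ have rank at most $R$, and let $\psi:\F_2^n\to\R$ be supported on at most $K$ points.
Suppose that $\pi(x,y)=P(x,y)^2\,\psi(z(x,y))^2$ is a probability distribution with uniform marginals.
Then $(X,Y)\sim\pi$ satisfies
\[
H(X\mid Y)\ge 2nk-6\log(KR).
\]
\end{theorem}

Comparing the two bounds proves the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
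If $q^2<n/d$, the claimed bound is below $1$ and there is nothing to prove.
Otherwise, Lemmas~\ref{lem:exist} and~\ref{lem:upper} and Theorem~\ref{thm:entropy} give
\[
2nk-6\log(KR)\le H(X\mid Y)\le2(n-d)k+\log(K^2R).
\]
Hence $7\log R\ge2dk-8\log K$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound follows from Lemma~\ref{lem:easy}, since $en/d\le2^b$.

For the lower bound, let $k=\lfloor(b-2)/3\rfloor$ and $q=2^k$.
We have $b\ge30\log e>40$, so $k\ge(b-4)/3\ge3b/10$.
Write the first player's field elements in some basis of $\F$ over $\F_2$, and the second player's in the dual basis for the trace form.
Then $g_q$ is the inner product modulo $2$ of the strings
\[
(u,\,v,\,uv,\,c,\,1)\qquad\text{and}\qquad(\alpha,\,\beta,\,\gamma,\,1,\,\delta),
\]
each of length $3k+2\le b$.
After padding with zeros, $f\circ g_q^n$ is a submatrix of $f\circ\IP_b^n$.
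By Theorem~\ref{thm:formal},
\[
\log\srank(f\circ\IP_b^n)\ge\frac d7\Bigl(2k-8\log\frac{en}{d}\Bigr)
\ge\frac d7\Bigl(\frac{3b}{5}-\frac{8b}{30}\Bigr)=\frac{bd}{21}.\qedhere
\]
\end{proof}

\section{Entropy from Low Rank: Proof of Theorem~\ref{thm:entropy}}\label{sec:entropy}

The proof rests on two lemmas, which are established in Sections~\ref{ssec:info} and~\ref{ssec:lines}.
The first bounds mutual information on a rectangle.

\begin{lemma}\label{lem:info}
Let $(A,B)$ be a random pair in a finite set $\cA\times\cB$, with $\Pr[A=a,B=b]=N(a,b)^2$ for a real matrix $N$ of rank at most $R$.
Then $I(A;B)\le\log R$.
\end{lemma}

The second concerns a single block of the gadget.
Consider the directions $\theta_1=(1,0)$, $\theta_2=(0,1)$, and $\theta_3=(1,1)$ in $\F^2$.
For $w=(u,v)$ and $y=(\alpha,\beta,\gamma,\delta)$, define the \emph{slopes} of $y$ at $w$ by
\[
\sigma_1=\alpha+\gamma v,\qquad
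\sigma_2=\beta+\gamma u,\qquad
\sigma_3=\alpha+\beta+\gamma(u+v)+\sqrt\gamma.
\]

\begin{lemma}\label{lem:lines}
Fix a point $w\in\F^2$, and let $y$ range over $\F^3\times\F_2$.
\begin{enumerate}[label=(\roman*)]
\item For each $j$, the restriction of $y$ to the line $w+\F\theta_j$ and the pair $(y(w),\sigma_j)$ determine each other.
In particular, there are at most $2q$ possible restrictions to this line.
\item The tuple $(y(w),\sigma_1,\sigma_2,\sigma_3)$ determines $y$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Write $X=(W,C)$, $Z=z(X,Y)$, and $\ell=nk$.
The marginals are uniform, so
\begin{equation}\label{eq:marg}
H(X)=2\ell+n,\qquad H(Y)=3\ell+n.
\end{equation}
The variable $Z$ takes at most $K$ values.
Let
\[
\eta=H(W\mid Y,Z).
\]
Since $H(X\mid Y)\ge\eta$, it suffices to prove that $\eta\ge2\ell-6\log(KR)$.

For $j\in\{1,2,3\}$, we define three random $n$-tuples, with one entry for each block $i\in[n]$:
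\begin{itemize}
\item $L_j$ lists the lines $W_i+\F\theta_j$;
\item $T_j$ lists the restrictions of $Y_i$ to these lines;
\item $\Sigma_j$ lists the slopes $\sigma_j$ of $Y_i$ at $W_i$.
\end{itemize}
Here a line is a subset of $\F^2$, with no marked point, and a restriction is a function on that subset.
Note that $L_j$ is a function of $W$, and that $T_j$ is a function of $(Y,L_j)$.

\paragraph{Step 1: Conditioning on a rectangle.}
Fix $j$ and a value $(z,\Lambda,\tau)$ of $(Z,L_j,T_j)$ that has positive probability.
The pairs $(x,y)$ that produce this value are exactly those in the rectangle
\[
\bigl\{(w,c):\ w_i\in\Lambda_i\text{ and }c_i=z_i+\tau_i(w_i)\text{ for all }i\bigr\}
\times
\bigl\{y:\ y_i|_{\Lambda_i}=\tau_i\text{ for all }i\bigr\}.
\]
On this rectangle $\psi(z(x,y))$ is the constant $\psi(z)$.
The conditional law of $(X,Y)$ is therefore the entrywise square of a scalar multiple of a submatrix of $P$.
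Applying Lemma~\ref{lem:info} and averaging, we get $I(X;Y\mid Z,L_j,T_j)\le\log R$.
As $W$ is part of $X$,
\begin{equation}\label{eq:step1}
H(W\mid Y,Z,L_j)=H(W\mid Y,Z,L_j,T_j)\ge H(W\mid Z,L_j,T_j)-\log R.
\end{equation}

\paragraph{Step 2: The entropy left in the rectangle.}
We have $Y(W)=C+Z$.
By Lemma~\ref{lem:lines}(i), the tuples $(W,Z,L_j,T_j)$ and $(X,Z,\Sigma_j)$ thus determine each other.
By~\eqref{eq:marg} and the chain rule,
\[
H(W,Z,L_j,T_j)=2\ell+n+H(Z\mid X)+H(\Sigma_j\mid X,Z).
\]
There are $q$ lines in direction $\theta_j$, and at most $2q$ restrictions to each.
So $(Z,L_j,T_j)$ takes at most $Kq^n(2q)^n$ values, and its entropy is at most $\log K+2\ell+n$.
Subtracting,
\begin{equation}\label{eq:step2}
H(W\mid Z,L_j,T_j)\ge H(\Sigma_j\mid X,Z)+H(Z\mid X)-\log K.
\end{equation}
The chain rule also gives $\eta=H(L_j\mid Y,Z)+H(W\mid Y,Z,L_j)$.
Inserting~\eqref{eq:step1} and~\eqref{eq:step2}, we obtain
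\begin{equation}\label{eq:each}
\eta\ge H(L_j\mid Y,Z)+H(\Sigma_j\mid X,Z)+H(Z\mid X)-\log(KR)\qquad(j=1,2,3).
\end{equation}

\paragraph{Step 3: Summing over the three directions.}
Two lines in different directions meet in one point, so any two of $L_1,L_2,L_3$ determine $W$.
Hence $H(L_j\mid Y,Z)+H(L_{j'}\mid Y,Z)\ge\eta$ for $j\ne j'$.
Adding over the three pairs gives
\begin{equation}\label{eq:L}
\sum_{j=1}^3H(L_j\mid Y,Z)\ge\frac32\,\eta.
\end{equation}
The pair $(X,Z)$ determines $W$ and $Y(W)$.
By Lemma~\ref{lem:lines}(ii), the tuple $(X,Z,\Sigma_1,\Sigma_2,\Sigma_3)$ then determines $Y$.
Since $Z$ is a function of $(X,Y)$,
\begin{equation}\label{eq:S}
\sum_{j=1}^3H(\Sigma_j\mid X,Z)\ge H(Y\mid X,Z)=H(Y\mid X)-H(Z\mid X)\ge\eta+\ell-H(Z\mid X).
\end{equation}
The last inequality uses $H(Y\mid X)=H(X\mid Y)+H(Y)-H(X)\ge\eta+\ell$, which follows from~\eqref{eq:marg}.

Finally, we add the three inequalities~\eqref{eq:each} and apply~\eqref{eq:L} and~\eqref{eq:S}:
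\[
3\eta\ge\frac32\,\eta+\eta+\ell+2H(Z\mid X)-3\log(KR).
\]
Dropping the nonnegative term $2H(Z\mid X)$ and rearranging gives $\eta\ge2\ell-6\log(KR)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:info}}\label{ssec:info}

We use the extremal ratio discussed in Section~\ref{ssec:techniques}.
An orthonormal basis of the column space plays the role that the Hermite polynomials play in~\cite[Section~4]{DKPPS21}.

\begin{proof}[Proof of Lemma~\ref{lem:info}]
Let $h_1,\dots,h_r$ be an orthonormal basis of the column space of $N$, where $r\le R$.
Put $\kappa(a)=\sum_ih_i(a)^2$, so that $\sum_a\kappa(a)=r$.
By the Cauchy--Schwarz inequality, every vector $p$ in the column space satisfies $p(a)^2\le\kappa(a)\|p\|_2^2$.
Let $\mu_A$ and $\mu_B$ be the marginals of $A$ and $B$.
Taking $p$ to be column $b$ gives $N(a,b)^2\le\kappa(a)\mu_B(b)$.
By Jensen's inequality,
\[
I(A;B)=\E\Bigl[\log\frac{N(A,B)^2}{\mu_A(A)\mu_B(B)}\Bigr]
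\le\log\E\Bigl[\frac{\kappa(A)}{\mu_A(A)}\Bigr]
\le\log\sum_a\kappa(a)\le\log R.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lines}}\label{ssec:lines}

\begin{proof}[Proof of Lemma~\ref{lem:lines}]
We claim that, for every $t\in\F$ and each $j$,
\begin{equation}\label{eq:slope}
y(w+t\theta_j)=y(w)+\Tr(\sigma_jt).
\end{equation}
For $j=1,2$ this is immediate from Definition~\ref{def:gadget}.
For $j=3$, expanding gives
\[
y(u+t,v+t)=y(u,v)+\Tr\bigl((\alpha+\beta+\gamma(u+v))\,t\bigr)+\Tr(\gamma t^2),
\]
and $\Tr(\gamma t^2)=\Tr\bigl((\sqrt\gamma\,t)^2\bigr)=\Tr(\sqrt\gamma\,t)$.
This proves~\eqref{eq:slope}.
Part~(i) follows, because the function $t\mapsto\Tr(\sigma_jt)$ determines $\sigma_j$.

For part~(ii), the field has characteristic two, so $\sigma_1+\sigma_2+\sigma_3=\sqrt\gamma$.
This determines $\gamma$.
Then $\alpha=\sigma_1+\gamma v$ and $\beta=\sigma_2+\gamma u$, and $\delta$ is determined by $y(w)$.
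\end{proof}

\section{Consequences of the Lifting Theorem}\label{sec:apps}

\subsection{Feature Maps for Juntas}

\begin{proof}[Proof of Corollary~\ref{cor:kernel}]
There are at most $(m+1)^d$ monomials of degree at most $d$ in $m$ variables, which gives the upper bound.

For the lower bound, let $q$ be the largest power of two with $2nq^2\le m$.
Then $q\ge2$ and $q^2>m/(8n)$.
Label $2nq^2$ of the $m$ coordinates by the triples $(i,w,c)\in[n]\times\F^2\times\F_2$.
To a column $y\in\cY$, associate the example whose coordinate $(i,w,c)$ is $c+y_i(w)$ and whose remaining coordinates are $0$.
To a row $x\in\cX$, associate the function in $\cC_{f,m}$ that applies $f$ to the coordinates $(i,w_i,c_i)$ for $i\in[n]$.
This exhibits $f\circ g_q^n$ as a submatrix of the matrix of $\cC_{f,m}$.
Since $8n(en)^8\le(4n)^9\le\sqrt m$, Theorem~\ref{thm:formal} gives
\[
\srank(\cC_{f,m})\ge\Bigl(\frac{m}{8n(en)^8}\Bigr)^{d/7}\ge m^{d/14}.\qedhere
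\]
\end{proof}

\subsection{Intersections and Rational Approximation}

In this subsection, functions are total and $-1$ stands for ``true''.
We write $f\wedge f$ for the conjunction of two copies of $f$ on disjoint inputs, and use the same notation for matrices.
If $F=f\circ\IP_b^n$, then $F\wedge F=(f\wedge f)\circ\IP_b^{2n}$.

Let $\mathrm{rdeg}(f)$ be the least $D$ for which there are polynomials $A,B$ of degree at most $D$ with $B>0$ and $|f-A/B|\le1/3$ on the cube.
For a sign matrix $F$, let $\mathrm{rrank}(F)$ be the least $r$ for which there are matrices $A,B$ of rank at most $r$ with $B>0$ and $|F-A/B|\le1/3$ entrywise.
We use two results of Sherstov.

\begin{fact}[\cite{She13}]\label{fact:rdeg}
Every nonconstant $f:\{0,1\}^n\to\{\pm1\}$ satisfies $\tdeg(f\wedge f)=\Theta(\mathrm{rdeg}(f))$, with absolute implied constants.
\end{fact}

\begin{fact}[\cite{She21}]\label{fact:halfspace}
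There is an explicit halfspace $h_n:\{0,1\}^n\to\{\pm1\}$ with $\tdeg(h_n\wedge h_n)=\Omega(n)$.
\end{fact}

\begin{corollary}[Lifting for Rational Approximation]
For every nonconstant $f:\{0,1\}^n\to\{\pm1\}$ and every integer $b\ge30\log(2en)$,
\[
\log\mathrm{rrank}(f\circ\IP_b^n)=\Theta\bigl(b\cdot\mathrm{rdeg}(f)\bigr).
\]
\end{corollary}

\begin{proof}
For the upper bound, apply Lemma~\ref{lem:easy} to the numerator and the denominator.

For the lower bound, let $F=f\circ\IP_b^n$, and let $A,B$ attain $r=\mathrm{rrank}(F)$.
We use the construction of Beigel, Reingold, and Spielman~\cite{BRS95}.
The quantity
\[
1+\frac{A(x,y)}{B(x,y)}+\frac{A(x',y')}{B(x',y')}
\]
is at most $-1/3$ when $F(x,y)=F(x',y')=-1$, and is at least $1/3$ otherwise.
Clearing the positive denominators shows that $B\otimes B+A\otimes B+B\otimes A$ agrees in sign with $F\wedge F$.
This matrix has rank at most $3r^2$.
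Let $d=\tdeg(f\wedge f)$.
Theorem~\ref{thm:main}, applied to $f\wedge f$, gives $3r^2\ge2^{bd/21}$.
Since $b>70$, we have $\log3\le bd/42$, and so $\log r\ge bd/84$.
Fact~\ref{fact:rdeg} completes the proof.
\end{proof}

\begin{remark}[Closure under Intersection]
Theorem~\ref{thm:main} also gives a short derivation of the non-closure theorem of Bun and Juvekar~\cite{BJ26}, which we include only as an illustration.
Take $F=h_n\circ\IP_b^n$, with $h_n$ as in Fact~\ref{fact:halfspace} and $b$ a sufficiently large constant.
Each player then has $O(n)$ input bits.
Lemma~\ref{lem:easy} gives $\UPP(F)\le\log n+O(1)$, while Theorem~\ref{thm:main} gives $\UPP(F\wedge F)=\Omega(n)$.
\end{remark}

\appendix

\section{Additional Technical Facts}\label{sec:app}

\begin{proof}[Proof of Fact~\ref{fact:scaling}]
Let $\Omega$ be the support of $M$, and let $\nu$ be the uniform distribution on $\Omega$.
The distributions on $\Omega$ with uniform marginals form a compact convex set that contains $\nu$.
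Let $\pi$ minimize over this set the continuous function
\[
\Phi(\pi)=\sum_{(x,y)\in\Omega}\pi(x,y)\ln\frac{\pi(x,y)}{M(x,y)},
\]
where $0\ln0=0$.
Suppose that the set of points of $\Omega$ where $\pi$ vanishes has $\nu$-measure $\rho>0$.
Then, as $\epsilon\to0^+$,
\[
\Phi\bigl((1-\epsilon)\pi+\epsilon\nu\bigr)-\Phi(\pi)=\rho\,\epsilon\ln\epsilon+O(\epsilon).
\]
This is negative for small $\epsilon$, a contradiction.
So $\pi$ is positive on $\Omega$.
The gradient $1+\ln(\pi/M)$ is therefore orthogonal to every vector in $\R^\Omega$ whose row sums and column sums are all zero.
It follows that the gradient is a linear combination of the indicator vectors of the rows and columns.
Exponentiating gives $\pi(x,y)=a(x)a'(y)M(x,y)$ on $\Omega$ for positive weights $a,a'$, and both sides vanish outside $\Omega$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:binom}]
Let $t=d/n\le1$. Then
\[
\sum_{j=0}^n\binom nj t^{\,j-d}=t^{-d}(1+t)^n\le(en/d)^d=K.
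\]
For $j\le d$ we have $t^{\,j-d}\ge1$, which gives the first claim.
For $j\ge d$ and $\lambda\le t$ we have $t^{\,j-d}\ge\lambda^{j-d}$, which gives the second.
\end{proof}

\end{document}
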